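\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,indentfirst,cite}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Rey}{\mathrm{Re}}
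\newcommand{\one}{\mathbf{1}}

\title{Leray's Structure Theorem for the Compressible Magnetohydrodynamic Equations with Slip Boundary Conditions, Large Data and Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite energy weak solutions of the isentropic compressible magnetohydrodynamic equations in a three-dimensional exterior or bounded domain with slip boundary conditions. For adiabatic exponents $\ga>3$ we prove that every such solution is regular outside a compact set of times whose Hausdorff measure of dimension $(\ga+3)/(2\ga)<1$ vanishes. Near any other positive time the density is bounded in the whole domain, the momentum and induction equations hold in the strong sense, and the energy balance is an equality. The energy is arbitrary, the initial density may be unbounded and may vanish on any set, and no local energy inequality is assumed. The regular times are characterized by the dissipation alone. The compressible Navier--Stokes equations are included as a special case.
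\end{abstract}

\section{Introduction}

A viscous, resistive, isentropic conducting fluid in a domain $\Omega\subset\R^3$ is governed by the compressible magnetohydrodynamic (MHD) equations
\begin{equation}\label{mhd}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)+\na P=\mu\Delta u+(\mu+\lambda)\na\div u+\curl H\times H,\\
H_t-\curl(u\times H)=-\nu\curl\curl H,\qquad \div H=0.
\end{cases}
\end{equation}
Here $\rho\ge0$ is the density, $u$ the velocity, $H$ the magnetic field and $P=a\rho^\ga$ the pressure. The constants satisfy $a,\mu,\nu>0$ and $2\mu+3\lambda\ge0$.

The domain $\Omega$ is smooth. It is either the exterior of a bounded simply connected domain, or is itself bounded and simply connected. We impose the slip and perfect conductor conditions
\begin{equation}\label{bc}
u\cdot n=H\cdot n=0,\qquad \curl u\times n=\curl H\times n=0\qquad\text{on }\pa\Omega,
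\end{equation}
and, in the exterior case,
\begin{equation}\label{far}
(\rho,u,H)\to(\rho_\infty,0,0)\quad\text{as }|x|\to\infty,\qquad\rho_\infty\ge0.
\end{equation}
In the bounded case $\rho_\infty\ge0$ is just a reference value.

There are two global theories for such systems. The first treats small energy. It goes back to Hoff \cite{hoff} and, for classical solutions with vacuum, to Huang--Li--Xin \cite{hlx}. Li--Xu--Zhang \cite{lxz} extended it to \eqref{mhd} in $\R^3$, and Cai--Li \cite{cl} to the Navier--Stokes equations with slip boundaries. Chen--Huang--Shi obtained global classical solutions of \eqref{mhd}--\eqref{bc} in bounded domains \cite{chs1} and in exterior domains \cite{chs}. The last paper is our starting point. Its threshold for the energy depends on $\sup\rho_0$, $\|\na u_0\|_{L^2}$ and $\|\na H_0\|_{L^2}$. Recent work changes the form of the smallness condition \cite{xz}, or allows unbounded densities in two dimensions \cite{wz}, but some smallness is always required. For a range of small $\ga$, smooth Navier--Stokes flows in $\R^3$ can indeed blow up \cite{mrrs}.

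The second theory treats arbitrary data of finite energy. Weak solutions were constructed by Lions \cite{lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{fnp}, and for \eqref{mhd} by Hu--Wang \cite{hw}. Very little is known about their regularity. For the Navier--Stokes equations, Desjardins \cite{des} constructed more regular solutions for a short time from data with bounded density and $H^1$ velocity, and a weak solution agrees with a smooth one as long as the latter exists \cite{fjn}. Neither result says anything after the first singularity. For incompressible fluids the two theories are joined by the structure theorem of Leray \cite{leray}: a weak solution satisfying the strong energy inequality is regular outside a compact set of times, and this set has zero $\frac12$-dimensional Hausdorff measure \cite{sch}. We have not found a compressible counterpart in the literature, nor a proof that the density of a large weak solution is bounded at almost every time.

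The purpose of this paper is to prove the structure theorem for \eqref{mhd}--\eqref{far} when $\ga>3$. Leray's argument restarts a strong solution at almost every time and then uses uniqueness. It cannot be repeated here. At almost every time the density is only known to have the integrability $L^{5\ga/3-1}$, which is far below the critical space $L^{3(\ga+1)/2}$. It also has no derivatives and no lower bound.

Our proof has three steps. First, we show that if the dissipation is small on a range of time scales, then the pressure cannot concentrate. This is an iteration that starts from the energy bound, at a very large Reynolds number, and lowers the Reynolds number by a fixed factor at each step. Second, we compare the solution with a regularization of itself. It is defined at each time by a Moreau--Yosida minimization \cite{brezis} in the degenerate metric $L^2(\rho\,dx)$. The minimum is almost monotone when the regularization parameter decreases linearly in time, and this yields the $H^1$ estimate for a weak solution without any uniqueness theorem. Third, we bound the density.

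Several ingredients are borrowed. The relative energy is used as in \cite{fjn}. Its use for $\ve$-regularity is in the spirit of Albritton--Barker--Prange \cite{abp}, who treat incompressible flows. Subtracting from $u$ the field generated by the pressure follows Hoff \cite{hoff} and Sun--Wang--Zhang \cite{swz}. The critical scaling is that of Lei--Xin \cite{lx}. The third step rests on the commutator form of the effective viscous flux, due to Lions \cite{lions} and Desjardins \cite{des}.

We now fix the notation. We write $\int f$ for the integral over the spatial domain, $\|\cdot\|_p$ for the $L^p$ norm, and $L^qL^p$ for $L^q$ in time with values in $L^p$. Put
\begin{gather*}
\mu_1=2\mu+\lambda,\qquad P_\infty=P(\rho_\infty),\qquad \Pi=P-P_\infty,\qquad \MM(H)=H\otimes H-\tfrac12|H|^2I,\\
V=\{v\in L^6:\ \na v\in L^2,\ v\cdot n=0\text{ on the boundary}\},\\
\cA(v,\varphi)=\int(\mu_1\div v\div\varphi+\mu\curl v\cdot\curl\varphi).
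\end{gather*}
Our convention is $(m\otimes u):\na\varphi=m\cdot(u\cdot\na\varphi)$. The energy and the dissipation are
\[
E=\int\Big(\frac12\rho|u|^2+G(\rho)+\frac12|H|^2\Big),\qquad D=\cA(u,u)+\nu\|\curl H\|_2^2,
\]
where $G(\rho)=\rho\int_{\rho_\infty}^\rho\Pi(s)s^{-2}ds$. A \emph{test field} is a field $\varphi\in C_c^\infty(\overline\Omega)$ with $\varphi\cdot n=0$ on $\pa\Omega$.

A triple $(\rho,u,H)$ with $\rho\ge0$ and $\div H=0$ is a \emph{finite energy weak solution} if the following three conditions hold. First, for some $C_0<\infty$,
\begin{equation}\label{w1}
\esssup_{t>0}E\le C_0,\qquad u,H\in L^2(0,\infty;V),\qquad \rho\in L^\infty_{\rm loc}([0,\infty);L^{3/2})\ \text{ if }\rho_\infty=0.
\end{equation}
Second, for all $\xi\in C_c^\infty(\overline\Omega)$ and all test fields $\varphi$, in $\mathcal D'(0,\infty)$,
\begin{equation}\label{w2}
\begin{cases}
\frac{d}{dt}\int\rho\xi=\int\rho u\cdot\na\xi,\\[1mm]
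\frac{d}{dt}\int\rho u\cdot\varphi=\int(\rho u\otimes u-\MM(H)):\na\varphi+\int\Pi\div\varphi-\cA(u,\varphi),\\[1mm]
\frac{d}{dt}\int H\cdot\varphi=\int(u\times H-\nu\curl H)\cdot\curl\varphi.
\end{cases}
\end{equation}
Third, the energy inequality holds in the differential form used in \cite{fnp}:
\begin{equation}\label{w3}
E'+D\le0\quad\text{in }\mathcal D'(0,\infty).
\end{equation}
The initial data enter only through the bound $C_0$.

We call $t_0>0$ a \emph{regular time} if, on some open interval $I\ni t_0$,
\begin{equation}\label{reg}
\begin{cases}
\rho\in L^\infty(\Omega\times I),\qquad \na u,\ \na H\in L^\infty(I;L^2)\cap L^2(I;L^6),\\
\mu_1\div u-\Pi,\ \curl u,\ \na H\in L^2(I;H^1),\\
(\rho u)_t+\div(\rho u\otimes u)\in\sqrt\rho\,L^2(I;L^2).
\end{cases}
\end{equation}
The remaining times in $[0,\infty)$, including $t=0$, form the closed set $\Sigma$ of \emph{singular times}. Our main result is the following.

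\begin{theorem}\label{th1}
Let $\ga>3$, and put
\[
\ka=\frac{\ga+3}{2\ga}\in\Big(\frac12,1\Big).
\]
For every finite energy weak solution of \eqref{mhd}--\eqref{far}, the set $\Sigma$ is compact and
\[
\mathcal H^\ka(\Sigma)=0.
\]
The equality $E'+D=0$ holds on $(0,\infty)\setminus\Sigma$. Moreover, $t_0>0$ is regular if and only if
\begin{equation}\label{crit}
\lim_{\si\to0+}\si^{-\ka}\int_{t_0-\si}^{t_0}\big(\|\na u\|_2^2+\|\na H\|_2^2\big)dt=0.
\end{equation}
\end{theorem}

In a bounded domain, this is the class of solutions produced by the scheme of \cite{fnp,hw} when it is run in spaces of tangential fields; see \cite[Chapter 7]{ns} for slip conditions. In an exterior domain one solves the problem in $\Omega_R=\Omega\cap B_R$ and lets $R\to\infty$ \cite[Section 7.11]{ns}. This limit is not known to preserve \eqref{w3}, so we treat it separately.

We call $(\rho,u,H)$ an \emph{invading domain solution} if it satisfies \eqref{w1}--\eqref{w2} and is a limit of finite energy weak solutions $(\rho_j,u_j,H_j)$ on $\Omega_{R_j}$, with $R_j\to\infty$, with \eqref{bc} on all of $\pa\Omega_{R_j}$, and with energies at most $C_0$. The convergence is the one given by the compactness theory: $\rho_j\to\rho$ a.e., $u_j\rightharpoonup u$ and $H_j\to H$ in $L^2_{\rm loc}$.

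\begin{theorem}\label{th2}
Let $\ga>3$ and let $\Omega$ be an exterior domain. For every invading domain solution, $\Sigma$ is compact and has Hausdorff dimension at most $\ka$, and $E'+D=0$ on $(0,\infty)\setminus\Sigma$.
\end{theorem}

\begin{remark}
Taking $H=0$ gives both theorems for the compressible Navier--Stokes equations. As $\ga\to\infty$, the exponent $\ka$ tends to the incompressible value $\frac12$. No derivative of $\rho$ can be expected in \eqref{reg}, because discontinuities of the density persist \cite{hoff}.
\end{remark}

\begin{remark}
By H\"older's inequality, \eqref{crit} holds at every $t_0\in(0,T]$ if
\[
\na u,\ \na H\in L^{\frac{4\ga}{\ga-3}}(0,T;L^2).
\]
This is a Serrin-type criterion for weak solutions with no hypothesis on the density. The criteria of \cite{swz,hl} concern strong solutions and assume that the density is bounded.
\end{remark}

\begin{remark}
The range $\ga>3$ contains the Tait law for liquids, but not the exponents of ideal gases. It is exactly the range in which a bounded dissipation rate is subcritical for the scaling of the equations. Lions' regularity theorem for stationary solutions \cite[Chapter 6]{lions} has the same restriction. We prove nothing for $\ga\le3$, and we do not claim that $\ka$ is optimal.
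\end{remark}

Section \ref{se2} collects elliptic estimates and elementary properties of weak solutions. Section \ref{se3} carries out the three steps described above. The theorems are proved in Section \ref{se4}.

\section{Preliminaries}\label{se2}

From now on $\ga>3$. The positive constants $C$ and $c$ depend only on $\Omega,\mu,\lambda,\nu,a,\ga,\rho_\infty$, $C_0$ and the Lebesgue exponents involved. They do not depend on $R$ or on the scaling parameters $K,r$ introduced below. We write $f\lesssim g$ for $f\le Cg$.

\subsection{Basic inequalities and elliptic estimates}

Let $O$ be one of the domains $r^{-1}\Omega$ or $r^{-1}\Omega_R$, where $0<r\le1$ and $R$ is large. Let $\bar f$ denote the mean of $f$ if $O$ is bounded, and $0$ otherwise. Let $\cP f$ be the gradient field, decaying at infinity, with
\[
\div\cP f=f-\bar f,\qquad \cP f\cdot n=0.
\]
Thus $\cA(\cP f,\varphi)=\mu_1\int f\div\varphi$ for $\varphi\in V$. Let $\cQ$ be the Helmholtz projection onto gradients.

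\begin{lemma}\label{lem-ell}
The following estimates hold on $O$, uniformly in $r$ and $R$.

(i) Let $1<p<3$ and $p^*=3p/(3-p)$. If $v\in L^{p^*}$, $\na v\in L^p$ and $v\cdot n=0$, then
\[
\|v\|_{p^*}\lesssim\|\na v\|_p\lesssim\|\div v\|_p+\|\curl v\|_p.
\]
In particular, $\|\cP f\|_{p^*}+\|\na\cP f\|_p\lesssim\|f\|_p$.

(ii) For $2\le p\le6$, the operators $\na\cP$ and $\cQ$ are bounded from $L^2\cap L^p$ to $L^p$.

(iii) If $z\in V$ and $\cA(z,\varphi)=\int f\cdot\varphi$ for all test fields, then
\[
\|\na z\|_4\lesssim\|f\|_{L^2+L^{12/7}}+\|\na z\|_2.
\]

On the fixed domain $\Omega$, the operator $\cQ$ is bounded on $L^p$ for $1<p<\infty$, and in (iii) one also has $\|\na z\|_{H^1}\lesssim\|f\|_2+\|\na z\|_2$.
\end{lemma}

\begin{proof}
On $\Omega$ these facts are classical. See \cite{wahl} for (i), \cite{ss} for $\cQ$, and \cite{adn} for the elliptic estimates; compare \cite[Section 2]{chs}. We check the uniformity.

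Statement (i) is invariant under dilations. On $\Omega_R$, its first inequality follows by extending $v$ into the obstacle and applying the inequality in $B_R$. A partition of unity and the div--curl estimates in $B_R$ and in a fixed domain $\Omega_{R_1}$ give, for $1<p<\infty$,
\[
\|\na v\|_p\lesssim\|\div v\|_p+\|\curl v\|_p+\|v\|_{L^p(\Omega_{R_1})}.
\]
For $p<3$ and large $R$ the last term can be dropped. Otherwise a limit as $R\to\infty$ would be a nonzero tangential field in $L^{p^*}(\Omega)$ with zero divergence and curl, contrary to (i) on $\Omega$. For $2\le p\le6$ the last term is at most $C\|\na v\|_2$. This gives (ii) for $\na\cP$ when $r=1$, and dilation only decreases the coefficient of the $L^2$ norm.

The boundaries of the domains $O$ are uniformly smooth. Hence on unit balls $B$, intersected with $O$, we have the local estimates
\begin{align*}
\|\cQ f\|_{L^p(B)}&\lesssim\|f\|_{L^p(2B)}+\|\cQ f\|_{L^2(2B)},\\
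\|\na z\|_{L^4(B)}&\lesssim\|f\|_{L^{12/7}(2B)}+\|\na z\|_{L^2(2B)}+\|z\|_{L^4(2B\cap\pa O)}.
\end{align*}
Sum their $p$-th and fourth powers, respectively, over a cover with bounded overlap. The dilation invariant trace inequality $\|z\|_{L^4(\pa O)}\lesssim\|\na z\|_2$ completes the proof.
\end{proof}

On $\Omega$, let $\psi[m]$ be the potential of $\cQ m$ that has mean zero or decays at infinity. Define $\cT$ on matrix fields by $\int(\cT S)\xi=\int S:\na\cP\xi$. By Lemma \ref{lem-ell}(i), $\cT$ is bounded on $L^p$ for $3/2<p<\infty$. If $Sn$ is normal on $\pa\Omega$, integration by parts gives $\cT S=\psi[\div S]$. In particular,
\begin{equation}\label{TM}
\na\cT\MM(H)=\cQ(\curl H\times H).
\end{equation}
The next lemma is the commutator estimate of \cite{lions,des} in the presence of a slip boundary.

\begin{lemma}\label{lem-comm}
For $u\in V$ put $\chi[m]=u\cdot\cQ m-\cT(m\otimes u)$. Let $\frac1p=\frac1q+\frac1s$ with $p>\frac32$, $s<\infty$ and $3<q\le\infty$. Then
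\begin{equation}\label{comm}
\|\chi[m]\|_p\lesssim\|u\|_q\|m\|_s,\qquad \|\na\chi[m]\|_p\lesssim\|\na u\|_q\|m\|_s.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is H\"older's inequality. For the second we may take $m\in C_c^\infty(\Omega)$. Let $\psi=\psi[m]$ and $y=\na\psi-m$. Then
\[
\na\chi[m]=\na(u\cdot\na\psi)-\cQ\pa_j(u^jm)=\cQ\big(\pa_j(u^jy)-\na\psi\div u+\pa_j\psi\na u^j\big).
\]
Since $\div y=0$, we have $\pa_j(u^jy)=\curl(y\times u)+y\cdot\na u$. Both $y$ and $u$ are tangential, so $(y\times u)\times n=0$ and $\cQ\curl(y\times u)=0$. Every remaining term is bounded by $C|\na u|(|m|+|\na\psi|)$.
\end{proof}

\subsection{Elementary estimates for weak solutions}

Let $\rho^\sharp=\rho\one_{\{\rho>2\rho_\infty+1\}}$. The energy bound gives, for a.e.\ $t$,
\begin{equation}\label{basic}
\|\rho^\sharp\|_{L^1\cap L^\ga}+\int\min\{\Pi^2,|\Pi|\}\le C,\qquad P_\infty\|u\|_2\lesssim1+\|\na u\|_2.
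\end{equation}
For the last inequality, note that $\{\rho<\rho_\infty/2\}$ has measure at most $C$. Put $V_0=V$ if $\rho_\infty=0$ and $V_0=V\cap L^2$ if $\rho_\infty>0$. Then $u(t)\in V_0$, and $\sqrt\rho v,\rho v\in L^2$ for all $v\in V_0$.

\begin{lemma}\label{lem-calc}
Assume \eqref{w1}--\eqref{w2}. The following hold on bounded time intervals.

(i) $\rho^\sharp\in L^{4\ga/3}L^{4\ga/3}$.

(ii) Let $\beta(\rho,t)$ be $C^1$ in $\rho$ and piecewise $C^1$ in $t$, with $|\beta|+|\rho\beta_\rho|+|\beta_t|\le C_\beta(1+\rho^{2\ga/3})$. Then
\begin{equation}\label{ren}
\pa_t[\beta(\rho,t)]+\div(\beta u)+(\rho\beta_\rho-\beta)\div u=\beta_t,
\end{equation}
with test functions that need not vanish on the boundary.

(iii) If $v\in L^\infty V_0$, $\na v\in L^4L^4$ and $v_t\in L^2L^2$, then
\begin{equation}\label{test}
\frac d{dt}\int\Big(\rho u\cdot v-\frac12\rho|v|^2\Big)=\int\rho(u-v)\cdot(v_t+u\cdot\na v)+\int\Pi\div v-\cA(u,v)-\int\MM(H):\na v.
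\end{equation}
\end{lemma}

\begin{proof}
Extend $\rho$ by zero, and extend $u$ as a Sobolev function. Since $\rho$ is locally square integrable, the theory of DiPerna--Lions \cite{dl} gives \eqref{ren}, at first with $\ga/2$ in place of $2\ga/3$. Suppose that $\beta\in L^\infty(L^2\cap L^3)$, $\beta_t\in L^\infty L^{6/5}$ and $\rho\beta_\rho-\beta=\beta^0+\beta^1$, where $\beta^1\in L^\infty L^3$ and $\beta^0$ is a constant that vanishes if $\rho_\infty=0$. Then \eqref{ren} yields
\begin{equation}\label{Pt}
(\cP\beta)_t=-\cQ(\beta u)-\beta^0\cQ u-\cP(\beta^1\div u-\beta_t)\in L^2L^2.
\end{equation}

Statement (i) is Lions' pressure estimate. Choose bounded smooth functions $\beta_N(\rho)\ge0$ with $\beta_N+|\rho\beta_N'|\lesssim(\rho^\sharp)^{\ga/3}$ that increase to $\rho^{\ga/3}$ for large $\rho$. Uniformly in $N$, we have
\[
\cP\beta_N\in L^\infty(L^2\cap L^6),\qquad\na\cP\beta_N\in L^\infty(L^2\cap L^3),\qquad(\cP\beta_N)_t\in L^2L^2.
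\]
The field $\cP\beta_N$ is admissible in the momentum equation, as one sees by smoothing $\beta_N(\rho)$ and cutting off at infinity. Since $\rho u\in L^2L^2$ and $\rho u\otimes u,\MM(H)\in L^1L^{3/2}$, we get a uniform bound for $\iint\Pi\beta_N$. This proves (i), and (ii) follows by truncation.

For smooth $v$ with bounded support, \eqref{test} follows by testing the first two equations of \eqref{w2} with $|v|^2/2$ and $v$. The general case follows by density. Indeed, $\rho u\otimes u\in L^{4/3}L^{4/3}$, $\Pi\in L^\infty L^2+L^{4/3}L^{4/3}$ and $\MM(H)\in L^{4/3}L^2$, while $\rho u$, $\rho v$ and $|v||\na v|$ belong to $L^2L^2$.
\end{proof}

When \eqref{ren} is integrated over an exterior domain below, the flux at infinity vanishes, because $u\in L^2L^6$ and $\beta\in L^\infty(L^2+L^{6/5})$.

Next we show that a bound on the dissipation controls the critical norm of $H$.

\begin{lemma}\label{lem-H}
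For each $\si_1\in(0,1]$ there is $M=M(\si_1)\ge1$ with the following property. If $0<\si_*<\si_1<t_0$ and $\int_{t_0-\si}^{t_0}D\,dt\le\si^\ka$ for all $\si\in[\si_*,\si_1]$, then $\int_{t_0-\si}^{t_0}\|H\|_3^2dt\le M\si$ for the same $\si$.
\end{lemma}

\begin{proof}
Let $h(\si)^2$ be the average of $\|H\|_3^2$ over $J=(t_0-\si,t_0)$. For $s,t\in J$, test the induction equation with the fixed field $\varphi=H(t)-H(s)$. Since $\|u\times H\|_2\le\|u\|_6\|H\|_3$, we get
\[
\|\varphi\|_2^2\lesssim(D(t)+D(s))^{1/2}\si^{(1+\ka)/2}(1+h(\si)).
\]
Now use $\|\varphi\|_3^2\le\|\varphi\|_2\|\varphi\|_6$. The average of $\|H(t)-H(s)\|_3^2$ over $J\times J$ is then at most $C\si^{\ka-1/2}(1+h(\si))^{1/2}$. By the triangle inequality,
\[
1+h(\si/2)\le\big(1+C\si^{(2\ka-1)/4}\big)(1+h(\si)).
\]
We have $\ka>\frac12$ and $h(\si_1)^2\lesssim\si_1^{-1/2}$, so iteration gives the claim.
\end{proof}

Finally we introduce a scaling with two parameters. Given $t_0>0$, $K\ge1$ and $0<r\le1$, put
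\[
\si=K^{-\frac{\ga-1}2}r,\qquad\Rey=K^{\frac{\ga+1}2}r.
\]
The \emph{$(K,r)$-rescaled solution} is
\[
\big(K^{-1}\rho,\ K^{-\frac{\ga-1}2}u,\ K^{-\frac\ga2}H\big)(rx,\,t_0+\si t).
\]
It solves the same problem on the dilated domain, with $\mu,\lambda,\nu,\rho_\infty$ replaced by $\mu/\Rey$, $\lambda/\Rey$, $\tilde\nu=\nu K/\Rey$ and $\rho_\infty/K$. We keep the letters $\rho,u,H,P_\infty,\Pi,G,E$ for the rescaled objects, while $\mu,\mu_1,\cA$ keep their original meaning. For the rescaled solution define
\[
d=\|\na u\|_2+K^{1/2}\|\na H\|_2,\qquad k=K^{-1/2}\|H\|_3,\qquad Z=\int\min\{\Pi^2,|\Pi|\}.
\]
Suppose that $\Rey\ge1$. Then $K^{(\ga-1)/2}r^2=\Rey^{2-\ka}\si^\ka\ge\si^\ka$. With the original solution on the right-hand sides, a change of variables gives
\begin{gather}
\int_{-L}^0d^2dt\lesssim\si^{-\ka}\int_{t_0-L\si}^{t_0}D\,dt,\qquad\int_{-L}^0k^2dt\le\si^{-1}\int_{t_0-L\si}^{t_0}\|H\|_3^2dt,\label{sc1}\\
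Z(t)=\frac{Z_K(t_0+\si t)}{K^\ga r^3},\qquad\text{where }Z_K=\int\min\{K^{-\ga}\Pi^2,|\Pi|\}.\label{sc2}
\end{gather}
By \eqref{basic}, there is $K_*\ge1$ such that for $K\ge K_*$ the rescaled solution satisfies
\begin{equation}\label{sc3}
P_\infty\le1,\qquad\overline{|\Pi|}\le\tfrac12.
\end{equation}
If $\Rey=1$, the same bound gives
\begin{equation}\label{sc4}
P_\infty\|u\|_{L^2\cap L^6}\lesssim K^{\frac{5-3\ga}4}+K^{\frac{1-\ga}2}\|\na u\|_2\le K^{-1}(1+\|\na u\|_2).
\end{equation}

\section{A priori estimates}\label{se3}

The key estimate is the following proposition. It involves only a compact range of time scales, so it will survive the limit $R\to\infty$.

\begin{proposition}\label{pr1}
For every $M\ge1$ there is $\delta\in(0,1)$, and for every $\si^*\in(0,1]$ there is then $\si_*\in(0,\si^*)$, with the following property. Let $(\rho,u,H)$ be a finite energy weak solution on $\Omega$ or $\Omega_R$, let $t_0>\si^*$, and assume that
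\begin{equation}\label{key1}
\int_{t_0-\si}^{t_0}D\,dt\le\delta\si^\ka,\qquad\int_{t_0-\si}^{t_0}\|H\|_3^2dt\le M\si\qquad\text{for all }\si\in[\si_*,\si^*].
\end{equation}
Then on $I=(t_0-\si_*/4,\,t_0+\si_*)$ there are fields $g_1,g_2$ such that
\begin{equation}\label{key2}
\cA(u,\varphi)=\int\Pi\div\varphi+\int(\sqrt\rho g_1+\curl H\times H)\cdot\varphi,\qquad\cA(H,\varphi)=\int g_2\cdot\varphi
\end{equation}
for all test fields $\varphi$, and
\begin{equation}\label{key3}
\esssup_I\big(\|\na u\|_2^2+\|\na H\|_2^2+\|\Pi\|_2^2\big)+\int_I\big(\|g_1\|_2^2+\|g_2\|_2^2+\|\Pi\|_3^3\big)dt\le C(\si_*).
\end{equation}
\end{proposition}

The proposition follows from Lemmas \ref{lem-decay}--\ref{lem-small}, in which $(\rho,u,H)$ denotes a $(K,r)$-rescaled solution with $K\ge K_*$. The density is bounded afterwards, in Lemma \ref{lem-rho}.

\subsection{Lower order estimates}

The next lemma says that large pressure is incompatible with small velocity gradients. It holds uniformly in the Reynolds number.

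\begin{lemma}\label{lem-decay}
Given $A,M\ge1$, there are $L\ge2$ and $\delta_1>0$ with the following property. Suppose that $\Rey\ge1$ and
\[
Z\le1\ \text{ a.e.\ on }(-L,0),\qquad\int_{-L}^0d^2dt\le\delta_1,\qquad\int_{-L}^0k^2dt\le ML.
\]
Then
\[
\int\min\{A^{-1}\Pi^2,|\Pi|\}\le\frac5A\quad\text{a.e.\ on }(-L/2,0).
\]
\end{lemma}

\begin{proof}
In this proof $C$ is independent of $A,M,L$, and $o(1)$ tends to zero with $\delta_1$ for fixed $M,L$. Let $\beta$ be a smooth nondecreasing function of $\Pi$ that vanishes for $\Pi\le1$ and equals $\Pi^{1/3}$ for $\Pi\ge2$. Put
\[
\Lambda=\int\Pi\beta,\qquad\Phi(\rho)=\rho\int_0^\rho\frac{(\Pi(s)-2)_+}{s^2}ds.
\]
From $Z\le1$, $P_\infty\le1$ and $\ga>3$ we have
\begin{equation}\label{d1}
\|\rho\one_{\{\Pi>1\}}\|_3+\|\beta+\rho\beta_\rho\|_{L^1\cap L^3}\lesssim1,\qquad\int_{\{\Pi>4\}}\Pi\lesssim\int\Phi\lesssim\min\{1,\Lambda\}.
\end{equation}

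Let $s\in(-L,0)$ satisfy $d(s)\le\delta_1^{1/4}$. This excludes a set of times of measure at most $\delta_1^{1/2}$. Let $v_0$ minimize $\|u(s)-v\|_2^2+\cA(v,v)$. Comparison with $v=u(s)$ and Lemma \ref{lem-ell}(iii) give
\[
\|u(s)-v_0\|_{L^2\cap L^6}+\|\na v_0\|_{L^2\cap L^4}\lesssim\delta_1^{1/4}.
\]
For $\alpha\in\{0,1\}$ put $v(t)=v_0+\alpha\cP\beta(t)$, $w=u-v$, and
\[
\cE=\int\Big(\frac12\rho|w|^2+\Phi+\frac12|H-H(s)|^2\Big).
\]
Then $\cE(s)\lesssim\alpha+\min\{1,\Lambda(s)\}+\delta_1^{1/2}$. By \eqref{ren}, the derivative of $\int(G-\Phi)$ is $-\int\min\{\Pi,2\}\div u$. Subtract from the energy inequality this identity, \eqref{test}, and the induction equation tested with $H(s)$. After dropping the dissipation we find
\begin{align*}
\cE'\le{}&-\int\rho w\cdot(v_t+u\cdot\na v)-\int\Pi\div v+\int\min\{\Pi,2\}\div u+\Rey^{-1}\cA(u,v)\\
&+\int\MM(H):\na v-\int(u\times H-\tilde\nu\curl H)\cdot\curl H(s).
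\end{align*}

By \eqref{d1} and \eqref{Pt},
\[
\|\na v\|_{L^2\cap L^3}\lesssim1,\qquad\|v_t+u\cdot\na v\|_2\lesssim d,\qquad\|\rho w\|_2\lesssim\cE^{1/2}+\|w\|_6\lesssim\cE^{1/2}+1+d.
\]
This bounds the first term. The third and fourth terms are at most $Cd$. The last two are at most $Cd(1+k)$, because
\[
\|H\|_4^2\le\|H\|_3\|H\|_6\lesssim kd,\qquad\tilde\nu\le\nu K,\qquad\|\na H(s)\|_2\le K^{-1/2}.
\]
For the second term, \eqref{sc3} gives $\int\Pi\div\cP\beta=\Lambda-\bar\Pi\int\beta\ge\Lambda/2$. Splitting at $\Pi=2$ gives $|\int\Pi\div v_0|\lesssim\delta_1^{1/4}(1+\Lambda^{3/4})$. Therefore
\begin{equation}\label{d2}
\cE'+\frac\alpha2\Lambda\le Cd\,(1+\cE+d+k)+C\delta_1^{1/4}(1+\Lambda).
\end{equation}
Since $\cE-E$ is absolutely continuous, this inequality may be integrated from $s$ for a.e.\ choice of $s$.

We use \eqref{d2} twice. With $\alpha=1$ and $s\in(-L,-3L/4)$, Gronwall's inequality gives
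\[
\int_{-3L/4}^0\Lambda\,dt\le C+o(1).
\]
For small $\delta_1$ there is therefore an admissible $s\in(-3L/4,-L/2)$ with $\Lambda(s)\le C/L$. With this $s$ and $\alpha=0$ we obtain $\cE\le C/L+o(1)$ on $(-L/2,0)$. On that interval, by \eqref{d1},
\[
\int\min\{A^{-1}\Pi^2,|\Pi|\}\le\frac{4Z}A+\int_{\{\Pi>4\}}\Pi\le\frac4A+\frac CL+o(1).
\]
Choose $L$ large and then $\delta_1$ small.
\end{proof}

\subsection{Higher order estimates}

Now let $\Rey=1$, so that $\tilde\nu\ge\nu$. We work on the time interval $(-1,1)$. Let $\tau(t)$ be continuous and piecewise linear, with $0<\inf\tau$, $\tau\le1$ and $|\tau'|\le c_0$. The constant $c_0\in(0,1)$ is fixed below. We regularize the pressure, the magnetic field and the velocity at the time scale $\tau(t)$.

\emph{The pressure.} Let $T(x)=x$ for $x\le1$ and $T(x)=3x^{1/3}-2$ for $x\ge1$. Put
\[
\pi=\tau^{-1}T(\tau\Pi),\qquad\varpi=\Pi-\pi\ge0,\qquad\Phi=\rho\int_0^\rho\frac{\varpi(s)}{s^2}ds.
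\]
Outside the set $\mathcal U=\{\tau\Pi>1\}$ we have $\pi=\Pi$ and $|\tau\pi|\le1$, and $\varpi$, $\Phi$, $\pa_\tau\pi$, $\pa_\tau\Phi$ vanish. On $\mathcal U$, since $P_\infty\le1$,
\begin{equation}\label{pi1}
\tau\pi>1,\quad\frac{\tau^2\pi^3}{27}\le\Pi\le\tau^2\pi^3,\quad\frac\ga3\pi\le\rho\pi_\rho\lesssim\pi,\quad\tau|\pa_\tau\pi|\le\pi,\quad\Phi+\tau|\pa_\tau\Phi|\lesssim\Pi.
\end{equation}
Moreover $\Phi(\rho)\ge\varpi(\rho/2)$, which is at least $c\Pi$ when $\tau\Pi$ is large. Hence, pointwise,
\begin{equation}\label{pi2}
\Pi\one_{\mathcal U}\lesssim\Phi+\tau\pi^2,\qquad\tau\pi^4\lesssim\tau^{-1}\varpi\pi+|\pi|^3.
\end{equation}
By \eqref{basic} and Lemma \ref{lem-calc}(i), $\pi\in L^\infty(L^2\cap L^3)\cap L^4L^4$.

\emph{The magnetic field.} Let $\cR=(I+\tau\tilde\nu\curl\curl)^{-1}$ be the resolvent on solenoidal tangential $L^2$ fields, defined through the form $\int\curl b\cdot\curl\varphi$. Put $b=\cR H$ and $B=H-b$. Then, for tangential $\varphi\in H^1$,
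\begin{equation}\label{ELb}
\tau\tilde\nu\int\curl b\cdot\curl\varphi=\int B\cdot\varphi.
\end{equation}
Define $\zeta\in V$ by $\cA(\zeta,\varphi)=-\int\MM(b):\na\varphi=\int(\curl b\times b)\cdot\varphi$.

\emph{The velocity.} Put $h=\mu_1^{-1}\cP\pi+\zeta$. At a.e.\ time let $v\in V_0$ be the unique minimizer of
\[
\int\rho|u-v|^2+\tau\cA(v-h,v-h).
\]
Put $w=u-v$, $z=v-h$ and $f=\rho w/\tau$. The Euler--Lagrange equation is
\begin{equation}\label{ELv}
\cA(z,\varphi)=\int f\cdot\varphi\qquad(\varphi\in V_0).
\end{equation}

Finally, with a constant $c_1\in(0,1)$ fixed below, define
\begin{align*}
\cM&=\frac12\Big(\|\sqrt\rho w\|_2^2+\tau\cA(z,z)+\|B\|_2^2+\tau\tilde\nu\|\curl b\|_2^2\Big)+\int\Phi,\\
Y&=\tau^{-1}\cM+c_1\|\pi\|_2^2+\|b\|_4^4,\\
g^2&=\tau^{-2}\big(\|\sqrt\rho w\|_2^2+\|B\|_2^2\big),\\
X&=g^2+\tau^{-1}\big(\|\na w\|_2^2+\|\na B\|_2^2\big)+\|\pi\|_3^3+\tau\|\pi\|_4^4,\qquad X_1=X+Y.
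\end{align*}
Comparison with $v=0$ shows that $Y\in L^\infty(-1,1)$, and then $X\in L^1(-1,1)$. These two bounds depend on $K$ and $\inf\tau$ and are used only qualitatively.

\begin{lemma}\label{lem-Y}
The constants $c_0,c_1$ can be chosen so that $Y'\le\Xi$ in $\mathcal D'(-1,1)$ for some $\Xi\in L^1(-1,1)$ satisfying
\begin{equation}\label{Yineq}
\Xi\le-cX+CY^{1/6}X+CY+CK^{-1}(1+X)\qquad\text{a.e.\ on }\{Y\le1\}.
\end{equation}
The constants do not depend on the function $\tau$.
\end{lemma}

\begin{proof}
\emph{Step 1: estimates at a fixed time.} Assume $Y\le1$. Since $g^2\lesssim Y/\tau$, the quantity $\Gamma=g^{1/2}X^{1/4}$ satisfies
\begin{equation}\label{Gam}
g\le\Gamma\lesssim\min\big\{X^{1/2},(YX/\tau)^{1/4}\big\}.
\end{equation}
We split $f$ into three parts. On $\{P\le2\}$ its $L^2$ norm is at most $Cg$. On $\{P>2\}\setminus\mathcal U$ we have $\rho^6\lesssim\pi^2$, so its $L^{12/7}$ norm is at most $\|\sqrt\rho\|_{12}\,g\lesssim g$. On $\{P>2\}\cap\mathcal U$ we have $\int\rho^3\lesssim\tau$ by \eqref{pi2}, and on this set
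\[
\|\rho w\|_{12/7}^2\le\|\rho\|_3^{3/2}\|\sqrt\rho w\|_2\|w\|_6\lesssim\tau^{1/2}\cdot\tau g\cdot(\tau X)^{1/2}.
\]
Thus
\begin{equation}\label{fbound}
\|f\|_{L^2+L^{12/7}}\lesssim\Gamma.
\end{equation}
Apply Lemma \ref{lem-ell}(iii) to \eqref{ELb}, to the equation for $\zeta$, and to \eqref{ELv}. We obtain
\begin{equation}\label{zb}
\begin{gathered}
\|\na b\|_2+\|\na\zeta\|_2+\|\na z\|_2\lesssim Y^{1/2},\\
\|\na b\|_4+\|b\|_\infty+\|\na\zeta\|_4\lesssim g+Y^{1/2},\qquad\|\na z\|_4\lesssim\Gamma+Y^{1/2}.
\end{gathered}
\end{equation}
By interpolation,
\begin{equation}\label{z3}
\|\na(z+\zeta)\|_3^3\lesssim Y^{1/2}X_1.
\end{equation}
Let $S=|\na v|+|\pi|$. Lemma \ref{lem-ell}(ii) and \eqref{Gam}--\eqref{z3} give
\begin{equation}\label{S}
\|S\|_2\lesssim Y^{1/2},\quad\|S\|_{12/5}\lesssim Y^{1/4}X_1^{1/6},\quad\|S\|_{L^2\cap L^3}\lesssim X_1^{1/3},\quad\|S\|_{L^2\cap L^4}\lesssim(X_1/\tau)^{1/4}.
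\end{equation}
Also,
\begin{equation}\label{ug}
\|\na u\|_2\lesssim Y^{1/2}+(\tau X)^{1/2},\qquad g\|\na u\|_2\lesssim Y^{1/2}X^{1/2}.
\end{equation}

Next we estimate $b_t$. For solenoidal tangential $\varphi\in L^2$, the induction equation gives
\[
\int b_t\cdot\varphi=-\frac1\tau\int(B+\tau'\cR B)\cdot\varphi+\int\curl(u\times b)\cdot\cR\varphi+\int(u\times B)\cdot\curl\cR\varphi.
\]
There is no boundary term, because $u\times b$ is normal on the boundary. Lemma \ref{lem-ell}(iii) shows that $\|\curl\cR\varphi\|_3\lesssim\tau^{-1}\|\varphi\|_2$. Hence
\begin{equation}\label{bt}
\|b_t\|_2\lesssim g+\|\na u\|_2(g+Y^{1/2})\lesssim X_1^{1/2}.
\end{equation}

At times when $Y>1$, the estimates of this step and of Step 3 remain true with constants depending on $\esssup Y$. In particular $v\in L^\infty V_0$, $\na v\in L^4L^4$ and $\zeta_t\in L^2V$, and all the terms below are integrable in time.

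\emph{Step 2: the evolution of $\cM$.} We have
\[
\cM=E-N-\int(G-\Phi)-\frac12\int H\cdot b,
\]
where
\[
N=\max_{\tilde v\in V_0}\Big\{\int\Big(\rho u\cdot\tilde v-\frac12\rho|\tilde v|^2\Big)-\frac\tau2\cA(\tilde v-h,\tilde v-h)\Big\},
\]
and the maximum is attained at $v$. We need only a lower bound for $N'$. Fix $t$, and at times $t'>t$ use the competitor
\[
\tilde v(t')=v(t)+\mu_1^{-1}\cP\big(\pi(t')-\pi(t)\big).
\]
By \eqref{Pt} it is admissible in \eqref{test}. It satisfies $\tilde v(t')-h(t')=z(t)-\zeta(t')+\zeta(t)$. This gives a lower bound for $N(t+\eta)-N(t)$. Divide it by $\eta$, integrate in $t$ against a nonnegative test function, and let $\eta\to0+$. All terms converge, by the integrability properties listed in the proof of Lemma \ref{lem-calc} and the continuity of time translations in $L^p$ for $p<\infty$. We get, in $\mathcal D'$,
\begin{align*}
N'\ge{}&\int\rho w\cdot\big(\mu_1^{-1}(\cP\pi)_t+u\cdot\na v\big)+\int\Pi\div v-\cA(u,v)+\int(\curl H\times H)\cdot v\\
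&-\frac{\tau'}2\cA(z,z)-\tau\int\MM(b)_t:\na z.
\end{align*}
From \eqref{ren} and the induction equation,
\begin{align*}
\frac d{dt}\int(G-\Phi)&=-\int\pi\div u-\tau'\int\pa_\tau\Phi,\\
\frac12\frac d{dt}\int H\cdot b&=\int(u\times H-\tilde\nu\curl H)\cdot\curl b-\frac{\tau'}2\tilde\nu\|\curl b\|_2^2.
\end{align*}

Subtract these three relations from the energy inequality. The dissipative terms combine into the following two expressions, which we evaluate by \eqref{ELv} and \eqref{ELb}:
\begin{align*}
\cA(u,w)&=\cA(w,w)+\tau^{-1}\|\sqrt\rho w\|_2^2+\int\pi\div w+\int(\curl b\times b)\cdot w,\\
\tilde\nu\int\curl H\cdot\curl B&=\tilde\nu\|\curl B\|_2^2+\tau^{-1}\|B\|_2^2.
\end{align*}
The pressure terms then add up to $-\int\varpi\div v$, where $\div v=\mu_1^{-1}(\pi-\bar\pi)+\div(z+\zeta)$. The magnetic terms add up to
\[
\int\big(w\cdot(\curl b\times B)-v\cdot(\curl B\times H)\big).
\]
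In the derivative of $\cM/\tau$, the terms containing $\tau'\cA(z,z)$ and $\tau'\|\curl b\|_2^2$ cancel. The other explicit multiples of $\tau'$ are at most
\[
|\tau'|\Big(g^2+\tau^{-2}\int(\Phi+\tau|\pa_\tau\Phi|)\Big)\lesssim c_0X,
\]
by \eqref{pi1}. We arrive at
\begin{equation}\label{Mineq}
\Big(\frac\cM\tau\Big)'+g^2+\frac1\tau\Big(\cA(w,w)+\nu\|\curl B\|_2^2+\frac1{\mu_1}\int\varpi\pi\Big)\le Cc_0X+\sum_{i=1}^4I_i,
\end{equation}
where
\begin{align*}
I_1&=-\int f\cdot\big(\mu_1^{-1}(\cP\pi)_t+u\cdot\na v\big),\\
I_2&=\frac1\tau\int\varpi\big(\mu_1^{-1}\bar\pi-\div(z+\zeta)\big),\\
I_3&=\frac1\tau\int\big(B\cdot\curl(v\times b)+\MM(B):\na v+w\cdot(\curl b\times B)\big),\\
I_4&=\int\MM(b)_t:\na z.
\end{align*}

\emph{Step 3: the error terms.} We have $|\rho\pi_\rho-\pi-\ga P_\infty|\lesssim|\pi|$ and $|\pa_\tau\pi|\le\pi^2$. So \eqref{Pt} reads
\[
(\cP\pi)_t=-\cQ(\pi u)-\ga P_\infty\cQ u+\cP e,\qquad|e|\lesssim S(S+|\na w|).
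\]
Write $u=v+w$, and use $\|v\|_{12}\lesssim\|S\|_{12/5}$ and $\|w\|_6\lesssim\|\na w\|_2$. H\"older's inequality and \eqref{S} give
\begin{align*}
\|uS\|_{L^2\cap L^{12/5}}+\|e\|_{L^{6/5}\cap L^{4/3}}&\lesssim\|S\|_{12/5}\|S\|_{L^{12/5}\cap L^3}+\|\na w\|_2\|S\|_{L^3\cap L^4}\\
&\lesssim Y^{1/4}X_1^{1/2}+\tau^{1/4}X_1^{3/4}.
\end{align*}
The operator $\cP$ maps $L^{6/5}\cap L^{4/3}$ to $L^2\cap L^{12/5}$, which is the dual of the space in \eqref{fbound}. We multiply the two terms on the right by the first and the second bound in \eqref{Gam}, respectively. Using \eqref{sc4} for $P_\infty\cQ u$, we get
\[
|I_1|\lesssim Y^{1/4}X_1+K^{-1}(1+X).
\]

Next, $\int\varpi\lesssim\tau Y$, $|\bar\pi|\le1$ and $\|\varpi\|_{4/3}\le\tau^2\|\pi\|_4^3\le\tau^{5/4}X^{3/4}$. Hence
\[
|I_2|\lesssim Y+\tau^{1/4}X^{3/4}(\Gamma+Y^{1/2})\lesssim Y+Y^{1/4}X_1.
\]
Since $\|B\|_{H^1}^2+\|\na w\|_2^2\lesssim\tau X$, estimate \eqref{zb} gives
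\[
|I_3|\lesssim g\|\na v\|_2\big(\|\na b\|_3+\|b\|_\infty\big)+\frac1\tau\big(\|B\|_4^2\|\na v\|_2+\|w\|_6\|\na b\|_2\|B\|_3\big)\lesssim Y^{1/2}X_1.
\]
Finally, by \eqref{bt},
\[
|I_4|+\big|(\|b\|_4^4)'\big|\lesssim\|b\|_6\|b_t\|_2\big(\|\na z\|_3+\|b\|_6^2\big)\lesssim Y^{1/2}X_1.
\]

\emph{Step 4: the evolution of $\|\pi\|_2^2$.} By \eqref{ren},
\[
(\|\pi\|_2^2)'=-\int q\div u+2\tau'\int\pi\pa_\tau\pi,\qquad q=2\pi\rho\pi_\rho-\pi^2.
\]
Outside $\mathcal U$ we have $q=(2\ga-1)\pi^2+2\ga P_\infty\pi$, and on $\mathcal U$ we have $\pi^2\le q\lesssim\pi^2$. Since $\pi\ge-1$, it follows that $q\pi\ge|\pi|^3-C\pi^2$ and $|q|\lesssim\pi^2+|\pi|$. Insert
\[
\div u=\mu_1^{-1}(\pi-\bar\pi)+\div(z+\zeta)+\div w.
\]
Use \eqref{z3} and, in a bounded domain, $|\bar\pi|\,\|\pi\|_1\le\|\pi\|_2^2$. For every $\eta\in(0,1)$ we get
\begin{equation}\label{pi3}
(\|\pi\|_2^2)'+\frac1{\mu_1}\|\pi\|_3^3\le\eta\tau\|\pi\|_4^4+\frac{C_1}{\eta\tau}\|\na w\|_2^2+CY^{1/6}X_1+CY+Cc_0X,
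\end{equation}
where $C_1$ does not depend on $c_1$.

Add $c_1$ times \eqref{pi3} to \eqref{Mineq}. First fix $\eta$ so small that, by \eqref{pi2}, the term $c_1\eta\tau\|\pi\|_4^4$ is absorbed for every $c_1\le1$. Then fix $c_1$ so that the term with $C_1$ is absorbed. By \eqref{pi2}, what remains on the left controls $X$. Lastly fix $c_0$ so that $Cc_0X$ is absorbed. With Step 3 this proves \eqref{Yineq}.
\end{proof}

\begin{lemma}\label{lem-small}
There is $\ve\in(0,1)$ with the following property, after enlarging $K_*$. Let $\Rey=1$, and suppose that $Z+d^2(1+k^2)\le\ve$ on a subset of $(-1,-\frac12)$ of positive measure. Then the rescaled solution satisfies \eqref{key2} and \eqref{key3} on $(-\frac14,1)$, with the constant $C$.
\end{lemma}

\begin{proof}
For $0<\eta<c_0/4$ take
\[
\tau(t)=\max\{\eta,\,-c_0(t+\tfrac14)\}.
\]
On $(-1,-\frac12)$ we have $\tau\ge c_0/4$, so $\|\pi\|_2^2+\int\Phi\lesssim Z$ there. From \eqref{ELb} and $\tilde\nu=\nu K$,
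\[
\|B\|_{H^1}^2+\tilde\nu\|\curl b\|_2^2\lesssim d^2,\qquad\|b\|_4^4\lesssim\|H\|_4^4+\|B\|_4^4\lesssim k^2d^2+d^4.
\]
Comparison with $v=u$ now shows that $Y(s)\le C\ve$ for $s$ in the given set.

Let $Y_0$ be a small constant and let $K_*$ be large. By \eqref{Yineq},
\[
\Xi\le-cX+C(Y+K^{-1})\quad\text{on }\{Y\le Y_0\}.
\]
The function $Y-\int\Xi\,dt$ agrees a.e.\ with a nonincreasing function, so $Y$ has no upward jumps. If $\ve+K_*^{-1}$ is small, Gronwall's inequality and a first exit time argument give
\[
\esssup_{(-1/2,1)}Y+\int_{-1/2}^1X\,dt\le C(\ve+K^{-1})<Y_0,
\]
uniformly in $\eta$.

On $(-\frac14,1)$ we have $\tau=\eta$. Let $\eta\to0$. The bound for $\int X\,dt$ shows that $v\to u$ and $b\to H$ in $L^2V$, and $\pi\to\Pi$ pointwise. Along a subsequence, $\sqrt\rho w/\eta$ and $\mu B/(\eta\tilde\nu)$ converge weakly in $L^2L^2$ to some $g_1$ and $g_2$. The limits of \eqref{ELv} and \eqref{ELb} are \eqref{key2}, and \eqref{key3} follows by lower semicontinuity.
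\end{proof}

\begin{proof}[Proof of Proposition \ref{pr1}]
Let $\ve$ be as in Lemma \ref{lem-small}. Since $\ka<1$, we can fix $A\ge7$ with
\[
\vartheta^3:=5A^{\ka-1}\le\ve/2.
\]
Take $L$ and $\delta_1$ from Lemma \ref{lem-decay}. Choose $\delta$ so that $C\delta L^\ka\le\delta_1$ and $C\delta(1+M)\le\ve/2$, with $C$ sufficiently large.

By \eqref{basic}, there is a constant $Z_*\ge1$ such that $Z_K(t)\le Z_*$ for all $K\ge1$ and a.e.\ $t$. For an integer $N$, define $K_0$ by $Z_*^{1/3}K_0^{(\ga+3)/6}=\vartheta^{-N}$, and put
\[
K_j^\ga=A^jK_0^\ga,\qquad r_j^3=(5A^{-2})^jZ_*K_0^{-\ga}.
\]
The time units and Reynolds numbers of the $(K_j,r_j)$-rescalings satisfy
\[
\si_{j+1}\le\si_j/2,\qquad\Rey_j=\vartheta^{j-N}.
\]
Fix $N$ so large that $K_0\ge K_*$, $r_0\le1$ and $L\si_0\le\si^*$. Put $K=K_{N+1}$ and $\si_*=K^{-\ga}$, so that $\si_*<\si_N=K_N^{-\ga}$.

For $j=0$ we have
\begin{equation}\label{ind}
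Z_{K_j}\le K_j^\ga r_j^3\quad\text{a.e.\ on }(t_0-L\si_j,t_0).
\end{equation}
Suppose that \eqref{ind} holds for some $j\le N$. By \eqref{sc1}, \eqref{sc2} and \eqref{key1}, Lemma \ref{lem-decay} applies to the $(K_j,r_j)$-rescaled solution. It gives
\[
Z_{K_{j+1}}\le5A^{-1}K_j^\ga r_j^3=K_{j+1}^\ga r_{j+1}^3\quad\text{a.e.\ on }(t_0-L\si_j/2,t_0).
\]
This implies \eqref{ind} for $j+1$, so the last estimate holds for all $j\le N$.

Now rescale with $K$ and $r=K^{-(\ga+1)/2}=r_{N+1}/\vartheta$. The Reynolds number is $1$, the time unit is $\si_*$, and
\[
Z\le\vartheta^3\le\ve/2\ \text{ on }(-1,0),\qquad\int_{-1}^0d^2dt\lesssim\delta,\qquad\int_{-1}^0k^2dt\le M.
\]
By Chebyshev's inequality, Lemma \ref{lem-small} applies. Scaling back completes the proof.
\end{proof}

\subsection{Upper bound of the density}

We return to the original variables and the fixed domain $\Omega$. The energy inequality is no longer needed, and constants may now depend on the solution.

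\begin{lemma}\label{lem-rho}
Assume \eqref{w1}--\eqref{w2}, and let \eqref{key2}--\eqref{key3} hold on a bounded open interval $I$. Then every time in $I$ is regular, and $E'+D=0$ on $I$.
\end{lemma}

\begin{proof}
\emph{Step 1: an equation for the density.} Put $U=u-\mu_1^{-1}\cP\Pi$. By \eqref{key2} and Lemma \ref{lem-ell}, $\na H\in L^2H^1$, and so $\curl H\times H\in L^2L^2\cap L^1L^4$. Since $\rho^\sharp\in L^\infty L^{2\ga}$, the field $\sqrt\rho g_1$ belongs to $L^2(L^2+L^{12/7})$. Hence
\begin{equation}\label{U}
\na U\in L^\infty L^2\cap L^2L^4,\qquad\na u\in L^\infty L^2\cap L^3L^3,\qquad u,H\in L^9L^9.
\end{equation}
For the last inclusion we used $\|u\|_9\lesssim\|\na u\|_2^{2/3}\|\na u\|_3^{1/3}$.

We have $\rho u\in L^\infty(L^2\cap L^s)$ with $\frac1s=\frac16+\frac1{2\ga}<\frac13$. Therefore $\psi=\psi[\rho u]$ is bounded on $\Omega\times I$. Testing the momentum equation with $\cP\xi$, where $\xi\in C_c^\infty(\Omega)$, gives
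\[
\mu_1\div u=P+\psi_t+u\cdot\na\psi-W,\qquad W=\chi[\rho u]+\cT\MM(H)+P_\infty+\bar\Pi.
\]
In particular $\psi_t$ is locally square integrable up to the boundary. The function $\theta=\rho e^{\psi/\mu_1}$ is comparable to $\rho$. Let $\theta_0$ be a large constant. By the DiPerna--Lions regularization and the chain rule,
\begin{equation}\label{theta}
\frac d{dt}\int\rho\beta(\theta,t)=\int\rho\Big(\beta_t+\frac1{\mu_1}\theta\beta_\theta\,(W-P)\Big)
\end{equation}
whenever $\beta$ vanishes for $\theta\le\theta_0$, $\theta\beta_\theta$ is bounded, and $\sup_\theta|\beta_t|\in L^1(I)$. Fix a smooth nondecreasing function $\omega$ with $\omega=0$ on $[0,1]$ and $\omega=1$ on $[2,\infty)$.

\emph{Step 2: a small gain of integrability.} Define $p_1\in(3,4]$ by
\[
\frac1{p_1}=\max\Big\{\frac14,\ \frac29+\frac1{3\ga}\Big\}.
\]
We know that $\rho^\sharp\in L^{3\ga}L^{3\ga}$. So \eqref{comm} and \eqref{U} give $W\le C+W_0$ with $0\le W_0\in L^{p_1}L^{p_1}$. Apply \eqref{theta} with
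\[
\theta\beta_\theta=\omega(\theta/\theta_0)\min\{\theta,N\}^{\ga(p_1-1)-1}.
\]
Start from a time at which $\Pi\in L^3$. At that time $\int\rho\beta$ is bounded independently of $N$, because $p_1\le4$. Where $W_0\le P/4$ and $\theta\ge\theta_0$, we have $W\le P/2$. Where $W_0>P/4$, we have $\rho\theta\beta_\theta W\lesssim W_0^{p_1}$. Thus $\iint\rho\theta\beta_\theta P\le C$. Letting $N\to\infty$, we obtain $\Pi\in L^{p_1}L^{p_1}$ after shrinking $I$ by an arbitrarily small amount.

Let $\ga'=\ga/(\ga-1)$, so that $2\ga'<3$. For $p\in(3,p_1)$, interpolation gives $\Pi\in L^3L^p$ and $\na U\in L^{p/(p-2)}L^p$. Choosing $p$ close to $3$, we conclude that
\[
\ell(t):=\|\na u\|_{L^2\cap L^p}^2\in L^{\ga'}(I),\qquad\|u\|_{L^6\cap L^\infty}^2\lesssim\ell.
\]
Also, by \eqref{TM}, $\ell_0(t):=\|\cT\MM(H)\|_\infty+P_\infty+|\bar\Pi|\in L^1(I)$.

\emph{Step 3: the upper bound.} Let $y(t)\ge\theta_0$ be absolutely continuous. Put
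\[
\beta(\theta,t)=\int_0^{\theta/y(t)}\omega(s)\frac{ds}s,\qquad\omega_y=\omega(\theta/y).
\]
Split $\chi[\rho u]=\chi[(1-\omega_y)\rho u]+\chi[\omega_y\rho u]$. Since $(1-\omega_y)\rho\lesssim y$, Lemma \ref{lem-comm} bounds the first part in $L^6$, and its gradient in $L^{p_2}$ for $3<p_2<p$, by $C\ell y$. Its first estimate, with $q=\infty$, applies to the second part. Hence
\[
\|\chi[(1-\omega_y)\rho u]\|_\infty\lesssim\ell y,\qquad\int\rho\omega_y\big|\chi[\omega_y\rho u]\big|\lesssim\ell\int\rho^2\omega_y.
\]
On the support of $\omega_y$ we have $y\lesssim\rho$. So \eqref{theta} and Young's inequality give
\[
\frac d{dt}\int\rho\beta\le\int\rho\omega_y\Big(C\ell\rho+C\ell_0-c\rho^\ga-\frac{y'}y\Big)\le\int\rho\omega_y\Big(\ell_1-c_2y^\ga-\frac{y'}y\Big).
\]
Here $c_2>0$ and $\ell_1=C(\ell^{\ga'}+\ell_0)+c_2\theta_0^\ga\in L^1(I)$ do not depend on $y$.

Let $s\in I$, and let $y$ solve $y'=y(\ell_1-c_2y^\ga)$ with $y(s)=N\ge\theta_0$. Then $y\ge\theta_0$. The linear equation for $y^{-\ga}$ shows that $y(t)\le C(t-s)^{-1/\ga}$, uniformly in $N$. The integral $\int\rho\beta$ is nonincreasing. For a.e.\ $s$, its value at time $s$ tends to zero as $N\to\infty$. Therefore
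\[
\|\rho(t)\|_\infty\le C(t-s)^{-1/\ga}\quad\text{for a.e.\ }t>s\text{ in }I.
\]
On compact subintervals of $I$ it follows that $\sqrt\rho g_1\in L^2L^2$, $\na U\in L^2H^1$ and $\na\cP\Pi\in L^\infty L^6$. Comparing \eqref{w2} with \eqref{key2} gives $(\rho u)_t+\div(\rho u\otimes u)=-\sqrt\rho g_1$. This proves \eqref{reg}.

\emph{Step 4: the energy equality.} We have
\[
\frac12\int\rho|u|^2=\max_{v\in V_0}\int\Big(\rho u\cdot v-\frac12\rho|v|^2\Big).
\]
Apply \eqref{test} with the fixed field $v=u(t)$ between the times $t$ and $t\pm\eta$, and let $\eta\to0$ as in Lemma \ref{lem-Y}. The term $\int\rho(u-v)\cdot(u\cdot\na v)$ disappears in the limit, since $\rho u\in L^\infty L^3$. The two signs give opposite inequalities, so
\[
\frac12\frac d{dt}\int\rho|u|^2=\int\Pi\div u-\cA(u,u)+\int(\curl H\times H)\cdot u.
\]
The density is bounded, so \eqref{ren} applies to $G$. Since $u\times H\in L^2L^2$, the induction equation may be tested with $H$. The sum of the three identities is $E'+D=0$.
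\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{se4}

The two theorems have a common part. In Theorem \ref{th2}, let $D_j$ be the dissipation of $(\rho_j,u_j,H_j)$. Passing to a subsequence, let $\mathfrak m$ be the weak limit of the measures $D_j\,dt$ on $[0,\infty)$. In Theorem \ref{th1}, take the constant sequence, so that $\mathfrak m=D\,dt$. In both cases $\mathfrak m$ has mass at most $C_0$.

Suppose that \eqref{key1} holds at $t_0$ for all large $j$, with fixed $M$ and $\si^*$. Then \eqref{key2}--\eqref{key3} hold on a fixed interval around $t_0$, with a fixed bound. They pass to the limit, because $\rho_j\to\rho$ a.e.\ and $H_j\to H$ in $L^2_{\rm loc}$. By Lemma \ref{lem-rho}, $t_0$ is regular. We apply this observation twice.

First, take $M=1$ and $\si^*=1$. We have $\mathfrak m([t_0-1,t_0])\to0$ as $t_0\to\infty$, and $\|H_j\|_3^2\lesssim D_j^{1/2}$. So \eqref{key1} holds for every sufficiently large $t_0$ and all large $j$. Hence $\Sigma$ is bounded, and therefore compact.

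Second, we claim that $t_0>0$ is regular whenever
\begin{equation}\label{dens}
\Theta(t_0):=\limsup_{\si\to0+}\si^{-\ka}\mathfrak m([t_0-\si,t_0])=0.
\end{equation}
Choose $\si_1<\min\{1,t_0\}$ so that $\mathfrak m([t_0-\si,t_0])\le\si^\ka/4$ for $\si\le\si_1$. Let $M=M(\si_1)$ be given by Lemma \ref{lem-H}, and let $\delta$ be given by Proposition \ref{pr1}. Choose $\si^*\le\si_1$ so that $\mathfrak m([t_0-\si,t_0])\le\delta\si^\ka/4$ for $\si\le\si^*$, and let $\si_*$ be the corresponding number. By weak convergence on finitely many dyadic intervals, for all large $j$,
\[
\int_{t_0-\si}^{t_0}D_j\,dt\le\si^\ka\quad(\si_*\le\si\le\si_1),\qquad\int_{t_0-\si}^{t_0}D_j\,dt\le\delta\si^\ka\quad(\si_*\le\si\le\si^*).
\]
Together with Lemma \ref{lem-H}, this gives \eqref{key1} and proves the claim.

Near any regular time, \eqref{reg} and \eqref{basic} allow us to repeat Step 4 of Lemma \ref{lem-rho}. Thus $E'+D=0$ on $(0,\infty)\setminus\Sigma$.

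It remains to measure the sets $\Sigma_i=\{t>0:\Theta(t)>1/i\}$, whose union contains $\Sigma\setminus\{0\}$. Let $J\supset\Sigma_i$ be open and let $\eta>0$. Each $t\in\Sigma_i$ is the right endpoint of an interval $[t-\si,t]\subset J$ with $\si<\eta$ and $\si^\ka\le i\,\mathfrak m([t-\si,t])$. By Vitali's lemma there is a disjoint family of such intervals whose fivefold enlargements cover $\Sigma_i$. Letting $\eta\to0$, we obtain
\begin{equation}\label{cover}
\mathcal H^\ka(\Sigma_i)\le Ci\,\mathfrak m(J).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}]
By \eqref{cover} and $\ka<1$, each $\Sigma_i$ has Lebesgue measure zero. The measure $\mathfrak m=D\,dt$ is absolutely continuous, so $\mathfrak m(J)$ can be made arbitrarily small. Hence $\mathcal H^\ka(\Sigma_i)=0$ for all $i$, and $\mathcal H^\ka(\Sigma)=0$.

By Lemma \ref{lem-ell}(i), condition \eqref{crit} is the same as \eqref{dens}, so it implies regularity. Conversely, $D$ is bounded near a regular time, and then \eqref{crit} holds because $\ka<1$.
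\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By \eqref{cover}, $\Sigma$ is contained in a countable union of sets of finite $\mathcal H^\ka$ measure. Its Hausdorff dimension is therefore at most $\ka$.
\end{proof}

\end{document}
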